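\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\uu}{\mathbf u}
\newcommand{\jj}{\mathbf j}
\newcommand{\sfa}{\mathsf a}
\newcommand{\sfb}{\mathsf b}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}

\title{Existence of Quasi-Periodic Shock-Free Solutions\\
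for the Nonisentropic Compressible Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study global smooth solutions of the one-dimensional Euler equations for a polytropic gas with varying entropy. For every adiabatic exponent and almost every even, periodic, analytic entropy profile, of any size, we prove that every finite superposition of linear acoustic modes persists as an exact solution, for a set of amplitudes of density one at the origin. The solutions are real-analytic and quasi-periodic in time, with any prescribed number of independent frequencies. They contain a compression at every instant and never form a shock, in either direction of time. This answers, for such profiles and amplitudes, a question of Temple and Young on mixed acoustic modes. The equation for the displacement is a quasilinear wave equation with asymptotically integer frequencies. We treat its characteristic coordinates as additional unknowns in a Newton iteration. The linearized problem then splits, up to quadratic errors, into a wave equation with a potential and a transport equation with constant coefficients.
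\end{abstract}

\section{Introduction}

In Lagrangian coordinates, the one-dimensional motion of an inviscid gas obeys
\begin{equation}\label{euler}
v_t-u_x=0,\qquad u_t+p_x=0,\qquad \big(e+\tfrac12u^2\big)_t+(up)_x=0 .
\end{equation}
Here $v$ is the specific volume, $u$ the velocity, $p$ the pressure, and $e$ the internal energy. We consider a polytropic gas,
\begin{equation}\label{eos}
p=K e^{S/c_v}v^{-\gamma},\qquad e=\frac{pv}{\gamma-1},\qquad \gamma>1,
\end{equation}
where $S$ is the entropy and $K,c_v>0$ are constants. For $C^1$ solutions the third equation reduces to $S_t=0$. The entropy is thus a fixed profile $S(x)$, and the first two equations describe sound in an inhomogeneous medium. The basic question is which smooth solutions remain smooth.

For constant entropy the answer is known: a solution is global exactly when its data contain no compression. This goes back to Lax \cite{Lax}. It was proved for large data by Chen--Pan--Zhu \cite{CPZ}, and with a far-field vacuum by Chen--Chen--Zhu \cite{CCZ}. In particular, every nonconstant solution that is periodic in $x$ breaks down.

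When the entropy varies, a sufficiently strong compression still leads to breakdown \cite{CPZ,CCZ}, but a weak one need not. Chen--Young \cite{CY} gave shock-free examples with contact discontinuities. Chen--Chen--Zhu \cite{CCZ} constructed a global Lipschitz solution in which a compression is cancelled inside a layer of varying entropy, and called this phenomenon \emph{decompression}. In that example the compression disappears after a finite time.

A much stronger form of the phenomenon has been expected since the work of Majda, Rosales, Schonbek and Pego on resonant acoustics \cite{MR,MRS,Pego}: a periodic entropy profile should allow sound to persist forever without breaking. For the asymptotic model of \cite{MR}, Shefter--Rosales \cite{SR} observed numerically that solutions approach nonbreaking waves which are quasi-periodic in time. See \cite{KR} for related computations on \eqref{euler}. For the Euler equations themselves, Temple--Young \cite{TY09,TY} obtained time-periodic ``pure tones'', each bifurcating from a single nonresonant linear mode. In \cite{TY} they asked whether quasi-periodic mixed modes also persist. We are not aware of a published proof of this, even for two modes.

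This is a small divisor problem of a difficult type. Quasi-periodic solutions are classical for semilinear wave equations \cite{Kuksin,Wayne,Poschel}. They are also known for wave equations with first derivatives in the nonlinearity \cite{BBP}, for the forced Kirchhoff equation \cite{Montalto}, and for quasilinear dispersive equations \cite{BBM,BBHM}. For \eqref{euler}, the nonlinearity contains derivatives of top order and the linear frequencies are asymptotic to the integers. A linear reducibility theorem in a similar regime was proved by Berti--Feola--Procesi--Terracina \cite{BFPT}.

The present paper has three main points.

\paragraph{(i) Quasi-periodic solutions.}
For almost every analytic entropy profile and every finite set of modes, the linear superposition persists for a set of amplitudes of density one at the origin (Theorem \ref{main}). The entropy variation may be large. The solutions are analytic on $\RR\times\RR$, and they contain a compression at every time (Proposition \ref{compression}).

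\paragraph{(ii) Removal of the quasilinear terms.}
We solve at the same time for the flow and for coordinates that straighten both families of characteristics. In these coordinates the linearized Euler equations become $\Box+V$, with a scalar potential $V$. No pseudodifferential calculus is needed. Characteristic coordinates are classical \cite{CF}, and the conjugation of characteristics to a rotation was used in \cite{PLV} for a linear wave equation with a moving wall. Our use of an approximate inverse follows Moser \cite{Moser} and Zehnder \cite{Zehnder}. The diagonalization of $\Box+V$ follows the pattern of \cite{Kuksin,Poschel,BBM}.

\paragraph{(iii) The entropy profile as a parameter.}
Finitely many acoustic frequencies can be moved independently by changing the profile, while all the others hardly move. This gives the transversality needed to avoid resonances. The argument adapts an identity from inverse spectral theory \cite{PT}.

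\medskip
The paper is organized as follows. In \S2 we reduce \eqref{euler} to a scalar equation and fix the function spaces. In \S3 we state the main theorem and reduce it to a theorem on finite-dimensional families of profiles. The characteristic formulation and its linearization are given in \S4, and the iteration is carried out in \S5. Two further remarks are made in \S6. The appendix proves the spectral estimates. The proofs do not use the results of \cite{TY}.

\section{Basic setup}

\subsection{Quiet states and the displacement}
We choose units in which the pressure at rest is $1/\gamma$. Each profile $S(x)$ has a \emph{quiet state}
\[
u=0,\qquad p=1/\gamma,\qquad v=\bar v(x):=(\gamma K)^{1/\gamma}e^{S(x)/(\gamma c_v)} .
\]
Its Lagrangian sound speed is $Z=\bar v^{-1/2}$. Let $y$ be the acoustic travel time, $\dd y=\dd x/Z$, and regard
\[
w:=\log Z=-\frac{S}{2\gamma c_v}-\frac{\log(\gamma K)}{2\gamma}
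\]
as a function of $y$. We take $S$ even, periodic and analytic. After a dilation of $(t,x)$, the function $w$ is even, analytic and $2\pi$-periodic. Conversely, each such $w$ determines $S$ through $x=\int_0^ye^{w}$. We therefore call $w$ the entropy profile.

Put $u=\xi_t$ and $v=\bar v+\xi_x=\bar v\,(1+Z\xi_y)$. Then \eqref{euler}--\eqref{eos} hold provided that
\begin{equation}\label{wave}
Z(y)\,\xi_{tt}+\partial_yP\big(Z(y)\xi_y\big)=0,\qquad P(q):=\frac1\gamma(1+q)^{-\gamma}.
\end{equation}
We look for $\xi$ odd and $2\pi$-periodic in $y$. Such a solution is a spatially periodic flow on the line. It is also a flow in the closed tube $0\le y\le\pi$.

\subsection{Linear modes}
The linearization of \eqref{wave} is $Z\xi_{tt}=(Z\xi_y)_y$. For $\psi=Z^{1/2}\xi$ it reads
\[
\psi_{tt}-\psi_{yy}+Q\psi=0,\qquad Q:=Z^{-1/2}(Z^{1/2})'' .
\]
The operator $-\partial_y^2+Q$ on $(0,\pi)$ with Dirichlet conditions has the positive quadratic form $\int Z|\xi'|^2$. Denote its eigenvalues by $\lambda_j^2$, with $0<\lambda_1<\lambda_2<\cdots$. Denote its eigenfunctions by $\varphi_j$, with $\frac2\pi\int_0^\pi\varphi_j^2=1$ and $\varphi_j'(0)>0$. They extend to odd $2\pi$-periodic functions.

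Let $\TT=\RR/2\pi\ZZ$. Given modes $\jj=(j_1<\dots<j_\nu)$ and amplitudes $a\in\RR^\nu$, put
\begin{equation}\label{linear}
\lambda_\jj=(\lambda_{j_1},\dots,\lambda_{j_\nu}),\qquad
\xi_a(\theta,y)=Z(y)^{-1/2}\sum_{i=1}^\nu a_i\cos\theta_i\;\varphi_{j_i}(y),\quad \theta\in\TT^\nu .
\end{equation}
Then $\xi_a(\lambda_\jj t,y)$ solves the linearized equation.

\subsection{Function spaces}
For a function on $\TT^\nu\times\TT$, let
\[
\|f\|_{\sigma'}=\sum_{k\in\ZZ^\nu,\ l\in\ZZ}|\hat f(k,l)|\,e^{\sigma'(|k|+|l|)},\qquad |k|=\sum_i|k_i| .
\]
This is a Banach algebra norm, and we call $\sigma'$ the width. Fix any $\sigma>0$. Let $\cP$ be the separable Banach space of real profiles $w=\sum_{l\ge0}w_l\cos ly$ with $\|w\|_{4\sigma}<\infty$. The following lemma is proved in the appendix.

\begin{lemma}\label{spectral}
Each point of $\cP$ has a complex neighborhood on which all the $\lambda_j$ and $\varphi_j$ are holomorphic in $w$, and on which the following hold with a constant $C$, for all $\sigma\le\sigma'\le2\sigma$.
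\begin{enumerate}
\item[\rm(i)] $|\lambda_j-j|\le C/j$, $\ |\lambda_j|\ge1/C$, $\ \sup|\varphi_j|\le C$, and $|\lambda_j-\lambda_l|\ge1/C$ for $j\ne l$.
\item[\rm(ii)] A function $f$ that is odd in $y$ has an expansion $f=\sum_jf_j(\theta)\varphi_j$, and $\|f\|_{\sigma'}$ is equivalent, with constant $C$, to $\sum_{j,k}|\hat f_j(k)|e^{\sigma'(|k|+j)}$.
\item[\rm(iii)] If $W$ is even in $y$ and $W\varphi_l=\sum_jW_{jl}(\theta)\varphi_j$, then
\[
\sup_l\sum_{j,k}|\hat W_{jl}(k)|\,e^{\sigma'(|k|+|j-l|)}\le C\|W\|_{\sigma'} .
\]
\end{enumerate}
\end{lemma}

\section{Quasi-Periodic Solutions for Almost Every Entropy Profile}

\subsection{Main results}
A vector $\Omega\in\RR^\nu$ is Diophantine if, for some $n\ge1$, we have $|\Omega\cdot k|\ge n^{-1}|k|^{-n}$ for all $k\in\ZZ^\nu\setminus\{0\}$.

\begin{definition}\label{persist}
Given $w$ and $\jj$, let $\cA(w,\jj)$ be the set of $a\in\RR^\nu\setminus\{0\}$ with the following property. There are a Diophantine vector $\Omega$ and a real-analytic function $\Xi(\theta,y)$ on $\TT^\nu\times\TT$, even in $\theta$ and odd in $y$, with $|Z\Xi_y|\le\frac12$, such that $\xi(t,y)=\Xi(\Omega t,y)$ solves \eqref{wave} for all $(t,y)\in\RR^2$ and
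\begin{equation}\label{close}
|\Omega-\lambda_\jj|\le|a|^{1/2},\qquad \|\Xi-\xi_a\|_{C^2}\le|a|^{3/2}.
\end{equation}
\end{definition}

\begin{theorem}\label{main}
Let $\gamma>1$. Let $\mathbb P$ be any Borel probability measure on $\cP$ under which the coefficients $w_l$ are independent and have densities. Then, for $\mathbb P$-almost every profile $w$, every $\nu\ge1$ and every choice of modes $\jj$,
\[
\lim_{\eps\to0}\frac{\operatorname{meas}\{a\in\cA(w,\jj):|a|\le\eps\}}{\operatorname{meas}\{a\in\RR^\nu:|a|\le\eps\}}=1 .
\]
\end{theorem}

\begin{remark}
One may take $w_l$ uniformly distributed in $[-Me^{-5\sigma l},Me^{-5\sigma l}]$, with $M$ arbitrarily large. If $a$ is small and $\min_i|a_i|\ge|a|^{5/4}$, which also holds on a set of density one, then \eqref{close} shows that each $\Omega_i$ occurs in the time spectrum of the solution. So for $\nu\ge2$ these solutions are not periodic in time.
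\end{remark}

We deduce Theorem \ref{main} from a statement on $\nu$-parameter families of profiles. Write $D\l_{}$\unskip$\lambda_j(w)h$ for the derivative of $\lambda_j$ at $w$ in the direction $h$.

\begin{condition}\label{trans}
The functions $h_1,\dots,h_\nu$ are real cosine polynomials, and
\[
\sup_{j\ge1}\ \max_{1\le i\le\nu}\big|D\lambda_j(w)h_i-\mathbf 1_{\{j=j_i\}}\big|<\frac1{4(\nu+2)} .
\]
\end{condition}

\begin{theorem}\label{family}
Let $w\in\cP$ and $h_1,\dots,h_\nu$ satisfy Condition {\rm\ref{trans}}, and assume $\lambda_{j_i}(w)\notin\ZZ$ for all $i$. Put $w_s=w+\sum_is_ih_i$. There are positive constants $r,\kappa,\kappa',\eps_*,C$ such that, if $0<|a|\le\eps_*$ and $\min_i|a_i|\ge|a|^{1+\kappa}$, then
\[
\operatorname{meas}\{s\in[-r,r]^\nu:\ a\notin\cA(w_s,\jj)\}\le C|a|^{\kappa'} .
\]
\end{theorem}

Theorem \ref{family} is proved in \S4--\S5.

\subsection{Transversality of the frequencies}

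\begin{lemma}\label{probe}
For every $w\in\cP$ and every $\jj$, there are $h_1,\dots,h_\nu$ for which Condition {\rm\ref{trans}} holds at all points of a neighborhood of $w$.
\end{lemma}

\begin{proof}
All integrals are over $(0,\pi)$. Let $\sfa_j$ be the positive multiple of $Z^{-1/2}\varphi_j$ with $\int Z\sfa_j^2=1$, and let $\sfb_j=Z\sfa_j'/\lambda_j$. Then
\begin{equation}\label{dirac}
\sfa_j'=\lambda_j\sfb_j/Z,\qquad \sfb_j'=-\lambda_jZ\sfa_j,\qquad \textstyle\int\sfb_j^2/Z=1 .
\end{equation}
The product $F_j=\sfa_j\sfb_j$ vanishes at $0$ and $\pi$, is bounded in $L^2$ uniformly in $j$, and satisfies $F_j'=\lambda_j(\sfb_j^2/Z-Z\sfa_j^2)$. Differentiation of the Rayleigh quotient $\int Z\sfa'^2/\int Z\sfa^2$ gives
\begin{equation}\label{dlambda}
D\lambda_j(w)h=\tfrac12\int hF_j'=-\tfrac12\int h'F_j .
\end{equation}

Fix $l$. Let $(\tilde\sfa,\tilde\sfb)$ be a second solution of the differential equations in \eqref{dirac} with $j=l$, normalized by $\sfa_l\tilde\sfb-\tilde\sfa\sfb_l=1$. Put
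\[
H_l=\sfa_l\tilde\sfb+\tilde\sfa\sfb_l,\qquad W_1=\sfa_j\sfb_l-\sfa_l\sfb_j,\qquad W_2=\sfa_j\tilde\sfb-\tilde\sfa\sfb_j .
\]
Since $H_l'=2\lambda_l(\sfb_l\tilde\sfb/Z-Z\sfa_l\tilde\sfa)$, expansion of the products gives
\[
\Theta:=\frac{F_jH_l'}{\lambda_l}-\frac{F_j'H_l}{\lambda_j}
=\Big(\frac{\sfb_j\sfb_l}{Z}+Z\sfa_j\sfa_l\Big)W_2+\Big(\frac{\sfb_j\tilde\sfb}{Z}+Z\sfa_j\tilde\sfa\Big)W_1 .
\]
By \eqref{dirac}, $(W_1W_2)'=(\lambda_j-\lambda_l)\Theta$, and $W_1$ vanishes at both ends. Hence $\int\Theta=0$ for $j\ne l$. For $j=l$ we have $W_1=0$ and $W_2=1$, so $\int\Theta=2$. On the other hand, $\int\Theta=(\lambda_l^{-1}+\lambda_j^{-1})\int F_jH_l'$. Therefore
\[
\int F_jH_l'=\lambda_l\,\mathbf 1_{\{j=l\}} .
\]
Choose a cosine polynomial $h_i$ whose derivative is close in $L^2$ to $-2H_{j_i}'/\lambda_{j_i}$. By \eqref{dlambda}, Condition \ref{trans} holds at $w$. By Lemma \ref{spectral}(i) and Cauchy's estimates, the maps $w\mapsto D\lambda_j(w)h_i$ are equicontinuous in $j$. So the condition also holds near $w$.
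\end{proof}

\subsection{Proof of Theorem \ref{main}}
There are countably many $\jj$, so we fix one.

The set $\{(w,a):a\in\cA(w,\jj)\}$ is Borel. Indeed, require in Definition \ref{persist} that the Diophantine condition hold with a given $n$, and that $\Xi$ be holomorphic and bounded by $n$ on the strip of width $1/n$. By Montel's theorem, this defines a closed subset of $\cP\times(\RR^\nu\setminus\{0\})$. Hence the set $\mathcal E$ of profiles for which the conclusion fails is Borel. By Lemma \ref{probe} and separability, it suffices to prove $\mathbb P(\mathcal E\cap\mathcal U)=0$ for an open set $\mathcal U$ on which Condition \ref{trans} holds with fixed $h_1,\dots,h_\nu$. These $h_i$ are linearly independent.

Let $w\in\mathcal U$ satisfy $\lambda_{j_i}(w)\notin\ZZ$ for all $i$. Let $b_n(s)$ be the proportion of the shell $2^{-n-1}<|a|\le2^{-n}$ that lies outside $\cA(w_s,\jj)$. The proportion on which $\min_i|a_i|<|a|^{1+\kappa}$ is $O(2^{-n\kappa})$. By Theorem \ref{family} and Fubini's theorem,
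\[
\int_{[-r,r]^\nu}b_n(s)\,\dd s\le C\big(2^{-n\kappa}+2^{-n\kappa'}\big).
\]
Thus $\sum_nb_n(s)<\infty$, and so $w_s\notin\mathcal E$, for almost every $s\in[-r,r]^\nu$.

Since $D\lambda_{j_i}h_i\ne0$ on $\mathcal U$, the profiles in $\mathcal U$ with some $\lambda_{j_i}\in\ZZ$ form a null subset of each plane $w+\operatorname{span}(h_1,\dots,h_\nu)$. It follows that $\mathcal E\cap\mathcal U$ meets every such plane in a null set. Let $L$ bound the degrees of the $h_i$, and fix the coefficients $w_l$ with $l>L$. By Fubini's theorem, the corresponding section of $\mathcal E\cap\mathcal U$ is Lebesgue null in $\RR^{L+1}$. Hence $\mathbb P(\mathcal E\cap\mathcal U)=0$. \qed

\section{The Euler Equations in Characteristic Coordinates}

From now on we are in the setting of Theorem \ref{family}, and $\eps:=|a|$ is small. Let
\[
I=[-r,r]^\nu,\qquad \cO_0=\{s\in\CC^\nu:\max_i|s_i|<2r\}.
\]
We take $r$ so small that Lemma \ref{spectral} applies to $w_s$ for $s\in\cO_0$, the numbers $\lambda_{j_i}(w_s)$ stay at a positive distance from $\ZZ$ there, and Condition \ref{trans} holds at $w_s$ for $s\in I$. The quantities $Z,Q,\lambda_j,\varphi_j,\xi_a$ now refer to $w_s$. Constants $C$ may depend on $\gamma,\sigma,w,\jj$ and the $h_i$, but not on $a$ or $s$.

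\subsection{The extended system}
The unknown is $\uu=(\tau,\chi,\xi,m,\Omega)$. Here $\tau,\chi,\xi$ are functions of $(\theta,Y)\in\TT^\nu\times\TT$, while $m\in\CC$ and $\Omega\in\CC^\nu$ are constants. Put
\[
\omega=m\Omega,\qquad \partial_T=\omega\cdot\partial_\theta,\qquad \partial_\pm=\partial_T\pm\partial_Y,\qquad \Box=\partial_T^2-\partial_Y^2 ,
\]
and write $f_\pm=\partial_\pm f$. Along each line $\theta=\theta_0+\omega T$, we think of
\[
t=mT+\tau,\qquad y=Y+\chi
\]
as the physical coordinates. Only the derivatives $t_T=m+\tau_T$ and $t_Y=\tau_Y$ of $t$ will occur. The physical derivatives are
\[
D_t=\frac{y_Y\partial_T-y_T\partial_Y}{J},\qquad D_y=\frac{t_T\partial_Y-t_Y\partial_T}{J},\qquad J=t_Ty_Y-t_Yy_T .
\]
They commute. For fixed $\Omega$ they do not depend on $m$, since $\partial_T$, $t_T$ and $J$ are all proportional to $m$. Define
\[
q=Z(y)D_y\xi,\qquad c=(1+q)^{-\frac{\gamma+1}2},\qquad \Lambda=Z(y)\,c ,
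\]
and
\begin{equation}\label{EG}
E(\uu)=Z(y)D_t^2\xi+D_yP(q),\qquad G_\pm(\uu)=y_\pm\mp c\,t_\pm,\qquad G:=G_+ .
\end{equation}
The equation $E=0$ is \eqref{wave} in the new variables. The equations $G_\pm=0$ say that $\partial_\pm$ are the characteristic directions.

We call $\uu$ \emph{symmetric} if $\tau$ is odd in $\theta$ and even in $Y$, while $\chi$ and $\xi$ are even in $\theta$ and odd in $Y$. In that case $c$, $\Lambda$ and $J$ are even in each of $\theta$ and $Y$, the function $E$ has the parities of $\xi$, and
\begin{equation}\label{Gsym}
G_-(\theta,Y)=-G(\theta,-Y),\qquad G(-\theta,-Y)=G(\theta,Y).
\end{equation}
So it suffices to solve $E=G=0$. An object depending on $s$ is called \emph{real} if its value at $\bar s$ is the complex conjugate of its value at $s$.

We shall use the functions
\begin{equation}\label{Vg}
V(\uu)=-\Lambda^{-1/2}\,\Box\Lambda^{1/2},\qquad g_i(\uu)=\Lambda^{-1/2}J\,\partial_{\Omega_i}E .
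\end{equation}
For symmetric $\uu$, the potential $V$ is even in $\theta$ and in $Y$, and $g_i$ has the parities of $\xi$.

\subsection{The first approximation}
Let $\varrho$ be the solution, with $\theta$-dependence $e^{\pm\ii\theta_i}$, of
\begin{equation}\label{first}
(\lambda_\jj\cdot\partial_\theta+\partial_Y)\varrho=\frac{\gamma+1}2\,Z(Y)\,\partial_Y\xi_a(\theta,Y).
\end{equation}
The divisors are $\pm\lambda_{j_i}+l$ with $l\in\ZZ$, and they are bounded away from zero. Let $\tau_0$ and $-\chi_0$ be the even and odd parts of $\varrho$ in $Y$. Then
\[
\uu_0=(\tau_0,\chi_0,\xi_a,1,\lambda_\jj)
\]
is symmetric, real and holomorphic on $\cO_0$. We measure differences of unknowns by
\[
|\uu|_{\sigma'}=\sum_{|\alpha|\le3}\|\partial^\alpha_{\theta,Y}(\tau,\chi,\xi)\|_{\sigma'}+|m|+\eps|\Omega| .
\]
Note the weight $\eps$ on the frequency.

\begin{lemma}\label{maps}
Let $\sigma\le\sigma'\le2\sigma$. On the ball $|\uu-\uu_0|_{\sigma'}<\eps$, the maps $E$, $G$, $V-Q$, $g_i$ and $\partial_\Omega G$ are holomorphic and bounded by $C\eps$ in $\|\cdot\|_{\sigma'}$. On the ball of half the radius, their first derivatives are bounded by $C$ and their second derivatives by $C/\eps$. Moreover,
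\begin{equation}\label{initial}
\|E(\uu_0)\|_{2\sigma}+\|G(\uu_0)\|_{2\sigma}
+\big\|g_i(\uu_0)+2\lambda_{j_i}a_i\cos\theta_i\,\varphi_{j_i}\big\|_{2\sigma}\le C\eps^2 .
\end{equation}
\end{lemma}

\begin{proof}
On the ball, $\Omega$ is bounded, and $m-1$ and the derivatives of $(\tau,\chi,\xi)$ up to order three are $O(\eps)$. The series $w_s(Y+\chi)=\sum_lw_s^{(l)}(Y)\chi^l/l!$ converges in the algebra, and $J$ and $1+q$ are close to $1$. So the maps are holomorphic. They vanish when $\tau=\chi=\xi=0$ and $m=1$, for every $\Omega$. This gives the bound $C\eps$, and Cauchy's estimates give the bounds on the derivatives.

For $m=1$, the parts of $E$ and $G$ that are linear in $(\tau,\chi,\xi)$ are
\[
Z(\Omega\cdot\partial_\theta)^2\xi-(Z\xi_Y)_Y\qquad\text{and}\qquad-\partial_+(\tau-\chi)+\frac{\gamma+1}2Z\xi_Y ,
\]
with $Z=Z(Y)$. Both vanish at $\uu_0$. The derivative of the first in $\Omega_i$, divided by $Z^{1/2}$, equals $-2\lambda_{j_i}a_i\cos\theta_i\,\varphi_{j_i}$ at $\uu_0$. This proves \eqref{initial}.
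\end{proof}

\subsection{The linearized system}
We write a variation of $(\tau,\chi,\xi)$ as a reparametrization plus a change of $\xi$ alone. For functions $\eta^+,\eta^-,\zeta$, let $\eta$ be the vector field $\eta^+\partial_++\eta^-\partial_-$, and put
\begin{equation}\label{variation}
\dot\uu=\big(\eta t,\ \eta y,\ \eta\xi+\zeta,\ \dot m,\ \dot\Omega\big).
\end{equation}
A dot over any other quantity denotes its derivative at $\uu$ in the direction $\dot\uu$.

\begin{lemma}\label{triangular}
Let $\uu$ lie in the ball of Lemma {\rm\ref{maps}}. Put $\psi=\Lambda^{1/2}\zeta$ and $c_1=\frac{\gamma+1}2\Lambda/(1+q)$. Then
\begin{align}
\Lambda^{-1/2}J\,\dot E&=(\Box+V)\psi+\sum_i\dot\Omega_i\,g_i+\mathcal R_1,\label{linE}\\
\dot G&=-2c\,t_-\,\partial_+\eta^-+c_1t_+D_y\zeta+\dot\Omega\cdot\partial_\Omega G+\dot m\,\frac{y_T-c\,t_T}m+\mathcal R_2.\label{linG}
\end{align}
Each of $\mathcal R_1$ and $\mathcal R_2$ is a finite sum of products of three factors: a coefficient bounded by $C$, a derivative of order at most one of $E$ or $G_\pm$, and a derivative of order at most two of $\eta^\pm$ or $\zeta$.
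\end{lemma}

\begin{proof}
The terms in $\dot\Omega$ come from the definitions. Those in $\dot m$ follow because $E$ and $c$ do not depend on $m$. So let $\dot m=0$ and $\dot\Omega=0$.

For $D=D_t$ or $D_y$ and any $f$, we have
\[
(Df)^{\textstyle\cdot}=D\dot f-(D\dot t)\,D_tf-(D\dot y)\,D_yf .
\]
Also $\eta f=(\eta t)D_tf+(\eta y)D_yf$. Hence $\dot f=\eta f+f'$ implies $(Df)^{\textstyle\cdot}=\eta(Df)+Df'$. It follows that
\[
\dot c=\eta c-c_1D_y\zeta,\qquad \dot E=\eta E+\mathcal L\zeta,\qquad
\mathcal L\zeta:=D_t(ZD_t\zeta)-D_y(Zc^2D_y\zeta),
\]
where $Z=Z(y)$. By the identity
\[
J(D_tf_1+D_yf_2)=\partial_T(y_Yf_1-t_Yf_2)+\partial_Y(t_Tf_2-y_Tf_1),
\]
we obtain $J\mathcal L\zeta=\partial_T(A_1\zeta_T+A_2\zeta_Y)+\partial_Y(A_2\zeta_T+A_3\zeta_Y)$, with
\[
A_1=\frac ZJ(y_Y^2-c^2t_Y^2),\qquad A_2=\frac ZJ(c^2t_Tt_Y-y_Ty_Y),\qquad A_3=\frac ZJ(y_T^2-c^2t_T^2).
\]
Now $y_T=c\,t_Y+\frac12(G_++G_-)$ and $y_Y=c\,t_T+\frac12(G_+-G_-)$. So, up to multiples of $G_\pm$, we have $J=c(t_T^2-t_Y^2)$ and $(A_1,A_2,A_3)=(\Lambda,0,-\Lambda)$. Finally,
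\[
\partial_T(\Lambda\zeta_T)-\partial_Y(\Lambda\zeta_Y)=\Lambda^{1/2}(\Box+V)\psi .
\]
This proves \eqref{linE}.

Since $[\partial_+,\eta]=(\partial_+\eta^+)\partial_++(\partial_+\eta^-)\partial_-$, we also have
\begin{align*}
\dot G&=\partial_+(\eta y)-c\,\partial_+(\eta t)-\dot c\,t_+\\
&=\eta G+(\partial_+\eta^+)G+(\partial_+\eta^-)(G_--2c\,t_-)+c_1t_+D_y\zeta .
\end{align*}
This proves \eqref{linG}.
\end{proof}

The system \eqref{linE}--\eqref{linG} is triangular. The first equation determines $(\zeta,\dot\Omega)$, and the second then determines $(\eta^-,\dot m)$.

\section{The Iteration and the Proof of Theorem \ref{family}}

\subsection{First-order form of $\Box+V$}
We use indices $b\in\ZZ\setminus\{0\}$ and put $\lambda_{-j}=-\lambda_j$. The indices $\pm j_i$ are called \emph{tangential} and the others \emph{normal}. Let $\mathbf e_{\pm j_i}$ be $\pm$ the $i$th unit vector of $\ZZ^\nu$, and let $\mathbf e_b=0$ for normal $b$. For vectors $z=(z_b(\theta))$ and matrices $R=(R_{bb'}(\theta))$, define
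\[
\|z\|_{\sigma'}=\sum_{b,k}|\hat z_b(k)|e^{\sigma'(|k|+|b|)},\qquad
\|R\|_{\sigma'}=\sup_{b'}\,|b'|\sum_{b,k}|\hat R_{bb'}(k)|e^{\sigma'(|k|+||b|-|b'||)} .
\]
Then $\|Rz\|\le\|R\|\|z\|$ and $\|RR'\|\le\|R\|\|R'\|$ at each width. The factor $|b'|$ forces the diagonal entries of $R$ to be $O(1/|b|)$.

For $f=\sum_jf_j\varphi_j$, put $(\iota f)_b=e^{\ii\mathbf e_b\cdot\theta}f_{|b|}$. With $W=V(\uu)-Q$, define
\begin{gather*}
\cD(\uu)=\omega\cdot\partial_\theta+A(\omega)+R(\uu),\qquad
A(\omega)=\operatorname{diag}\big(\ii(\lambda_b-\omega\cdot\mathbf e_b)\big),\\
R(\uu)_{bb'}=\frac{\ii}{2\lambda_{b'}}\,e^{\ii(\mathbf e_b-\mathbf e_{b'})\cdot\theta}\,W_{|b||b'|}.
\end{gather*}
By Lemmas \ref{spectral} and \ref{maps}, for symmetric $\uu,\uu'$ in the ball of radius $\eps/2$,
\begin{equation}\label{Rbound}
\|R(\uu)\|_{\sigma'}\le C\eps,\qquad \|R(\uu)-R(\uu')\|_{\sigma'}\le C|\uu-\uu'|_{\sigma'} .
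\end{equation}
Identities that involve the unbounded operators $\partial_\theta$ and $A$ are understood with an arbitrarily small loss of width.

\begin{lemma}\label{recover}
If $\cD(\uu)z=\iota f+\mathfrak e$, then
\[
\psi=\sum_b\frac{\ii}{2\lambda_b}\,e^{-\ii\mathbf e_b\cdot\theta}z_b\,\varphi_{|b|}
\]
satisfies $\|\psi\|\le C\|z\|$ and $\|(\Box+V)\psi-f\|\le C(\|\mathfrak e\|+\|\partial_\theta\mathfrak e\|)$.
\end{lemma}

\begin{proof}
Put $\check z_b=e^{-\ii\mathbf e_b\cdot\theta}z_b$, define $\check{\mathfrak e}_b$ likewise, and let $F=f-W\psi$. The hypothesis reads $\partial_T\check z_b+\ii\lambda_b\check z_b=F_{|b|}+\check{\mathfrak e}_b$. With sums over $b=\pm j$, we get
\[
\partial_T\psi_j=\sum\Big(\frac{\check z_b}2+\frac{\ii\check{\mathfrak e}_b}{2\lambda_b}\Big),\qquad
\partial_T^2\psi_j+\lambda_j^2\psi_j=F_j+\sum\Big(\frac{\check{\mathfrak e}_b}2+\frac{\ii\,\partial_T\check{\mathfrak e}_b}{2\lambda_b}\Big).
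\]
The claim follows from Lemma \ref{spectral}.
\end{proof}

We divide the indices into blocks. Each normal index is a block, and the $2\nu$ tangential indices together form one block. For a constant block-diagonal matrix $\cN$, let $\cN_\alpha$ be its block $\alpha$. It is convenient to add an auxiliary one-dimensional block $\circ$, with $\cN_\circ=0$. For $k\in\ZZ^\nu$, consider the linear maps
\[
\mathcal H_{\alpha\beta}(k):\ X\longmapsto\ii(\omega\cdot k)X+\cN_\alpha X-X\cN_\beta
\]
on matrices of size $|\alpha|\times|\beta|$. These spaces have dimension at most $d:=4\nu^2$.

\subsection{The iteration}
Let $C_0$ be a large constant, and let $\kappa>0$ be a small number depending only on $\nu$. Put
\[
\eps_0=C_0\eps^2,\quad \eps_{n+1}=\eps_n^{4/3},\quad \delta_n=\eps_n^\kappa,\quad
N_n=\delta_n^{-\frac1{2d(\nu+1)}},\quad \sigma_n=\sigma(1+2^{-n}).
\]
Let $\Pi_n$ be the projection onto the Fourier modes in $\theta$ with $|k|\le N_n$.

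We construct sets $I=K_0\supset K_1\supset\cdots$, and on them unknowns $\uu_n$ and constant block-diagonal matrices $B_n$. Write $\omega_n=m_n\Omega_n$ and $\cN_n=A(\omega_n)+B_n$, and form $\mathcal H_{\alpha\beta}(k)$ with these. Then $K_{n+1}$ is defined as the set of $s\in K_n$ such that, for all $0<|k|\le N_n$,
\begin{align}
|\omega_n\cdot k+l|&\ge\delta_n^{1/2}&&\text{for all }l\in\ZZ,\label{NR1}\\
\|\mathcal H_{\alpha\beta}(k)^{-1}\|&\le\delta_n^{-1}&&\text{for all blocks }\alpha,\beta.\label{NR2}
\end{align}
Let $\cO_{n+1}$ be the complex $\delta_n^2$-neighborhood of $K_{n+1}$.

\begin{proposition}\label{iteration}
Let $\eps$ be small and $\min_i|a_i|\ge\eps^{1+\kappa}$. For each $n\ge0$ there are a symmetric real $\uu_n$, a constant block-diagonal matrix $B_n$, and matrices $\Phi_n$ and $R_n$, all holomorphic in $s\in\cO_n$, such that
\begin{gather}
\|E(\uu_n)\|_{\sigma_n}+\|G(\uu_n)\|_{\sigma_n}\le\eps_n,\qquad \|R_n\|_{\sigma_n}\le\eps_n^{1/2},\label{H1}\\
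\cD(\uu_n)\,\Phi_n=\Phi_n\big(\omega_n\cdot\partial_\theta+\cN_n+R_n\big).\label{H2}
\end{gather}
Here $\Phi_0=\mathrm{Id}$ and $B_0=0$. On $\cO_{n+1}$, at width $\sigma_{n+1}$,
\begin{equation}\label{H3}
|\uu_{n+1}-\uu_n|\le\eps_n^{9/10},\qquad \|B_{n+1}-B_n\|\le\eps_n^{1/2},\qquad
\|\Phi_{n+1}-\Phi_n\|\le\delta_n^{-2}\eps_n^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
For $n=0$ take $R_0=R(\uu_0)$. Then \eqref{H1} follows from \eqref{initial} and \eqref{Rbound} if $C_0$ is large. Suppose that the objects have been constructed up to step $n$. We drop the index $n$ from $\uu,\omega,\cN,\Phi,R,\Pi,\delta,N$.

We write $x\lessapprox x'$ if $x\le\delta^{-C_1}x'$, where $C_1$ is an absolute number. The notation is used a fixed finite number of times. We choose $\kappa$ so that $\kappa\le1/(20d)$ and $C_1\kappa\le1/10$ for the largest $C_1$ that occurs. For small $\eps$, each constant $C$, the factor $2^n$, and the factor $\eps^{-\kappa}$ are at most $\delta^{-1}$.

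We pass from $\sigma_n$ to $\sigma_{n+1}$ through a fixed number of equally spaced widths, which we do not display. In passing to the next width, a derivative costs a factor $\lessapprox1$. The operator $1-\Pi$ gains a factor $\exp(-N2^{-n}/C)\le\eps_n^2$. We also use $\eps^{-1}\le C\eps_n^{-1/2}$.

The rest of the proof is divided into five steps.

\medskip
\textbf{1.} \emph{The divisors on $\cO_{n+1}$.}
By \eqref{H3} at the earlier steps,
\begin{equation}\label{cumul}
|\uu-\uu_0|_{\sigma_n}\le C\eps^{9/5},\qquad \|B_n\|\le C\eps,\qquad
\|\Phi^{\pm1}-\mathrm{Id}\|\le C\delta_0^{-2}\eps\le C\eps^{4/5}.
\end{equation}
For $l<n$, the increments $\omega_{l+1}-\omega_l$ and $B_{l+1}-B_l$ are bounded by $C\eps_l^{2/5}$ on $\cO_{l+1}$. By Cauchy's estimates, their $s$-derivatives of order at most $d$ are bounded by
\begin{equation}\label{incr}
C\delta_l^{-2d}\eps_l^{2/5}\le C\eps_l^{1/4}
\end{equation}
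on the $\delta_l^2/2$-neighborhood of $K_{l+1}$, which contains $\cO_{n+1}$. The derivatives of $\lambda_b$ are bounded near $I$, uniformly in $b$, by Lemma \ref{spectral}(i).

So $\omega\cdot k$ and $\mathcal H_{\alpha\beta}(k)$ change by at most $CN\delta^2$ when $s$ moves from $K_{n+1}$ by a distance $\delta^2$. Hence \eqref{NR1}--\eqref{NR2} hold on $\cO_{n+1}$, up to a factor $2$.

The tangential block of $\cN$ is $O(\eps^{4/5})$, and its normal entries are $\ii\lambda_b+O(\eps)$. By Lemma \ref{spectral}(i), we also have $\|\mathcal H_{\alpha\beta}(0)^{-1}\|\le C$ whenever $\alpha\ne\beta$ and one of the two blocks is normal. From now on $s\in\cO_{n+1}$.

\medskip
\textbf{2.} \emph{The wave equation.}
Let $f=-\Lambda^{-1/2}JE$, so that $\|f\|\le C\eps_n$. Let $\tilde g_i=a_i\sin\theta_i\,\varphi_{j_i}$. For $(\dot\Omega,\mu)\in\CC^\nu\times\CC^\nu$, put
\[
\tilde f=f-\sum_i\big(\dot\Omega_i\,g_i+\mu_i\,\tilde g_i\big),\qquad \mathfrak r=\Phi^{-1}\iota\tilde f .
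\]
We require the $2\nu$ tangential components of $\mathfrak r$ to have zero mean in $\theta$. This is a linear system for $(\dot\Omega,\mu)$. By Lemma \ref{maps} and \eqref{cumul}, its matrix differs by $O(\eps^{9/5})$ from the direct sum of the matrices
\[
a_i\begin{pmatrix}-\lambda_{j_i}&\ii/2\\-\lambda_{j_i}&-\ii/2\end{pmatrix},\qquad i=1,\dots,\nu .
\]
Since $|a_i|\ge\eps^{1+\kappa}$, the system has a unique solution, and
\[
\eps\big(|\dot\Omega|+|\mu|\big)+\|\mathfrak r\|\lessapprox\eps_n .
\]
Using the inverses of $\mathcal H_{\alpha\circ}(k)$, we solve $(\omega\cdot\partial_\theta+\cN)\tilde z=\Pi\mathfrak r$, taking the tangential components of $\tilde z$ to have zero mean. Then $\|\tilde z\|\lessapprox\eps_n$. By \eqref{H2}, the vector $z=\Phi\tilde z$ satisfies
\[
\cD(\uu)z=\iota\tilde f+\Phi\big(R\tilde z-(1-\Pi)\mathfrak r\big),
\]
and the last term is $\lessapprox\eps_n^{3/2}$. Lemma \ref{recover} gives $\psi$, odd in $Y$, with $\|(\Box+V)\psi-\tilde f\|\lessapprox\eps_n^{3/2}$.

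The functions $V$, $f$ and $g_i$ are even in $\theta$, whereas $\tilde g_i$ is odd. Replacing $\psi$ by its even part in $\theta$ therefore removes the terms $\mu_i\tilde g_i$. Since $\omega,V,f,g_i$ are real, we may also replace $\psi(s)$ by $\frac12\big(\psi(s)+\overline{\psi(\bar s)}\big)$, and likewise $\dot\Omega$. We obtain a real $\dot\Omega$ and a real $\psi$, even in $\theta$ and odd in $Y$, such that
\begin{equation}\label{solveE}
\|\psi\|+\eps|\dot\Omega|\lessapprox\eps_n,\qquad
\Big\|(\Box+V)\psi+\sum_i\dot\Omega_i\,g_i-f\Big\|\lessapprox\eps_n^{3/2}.
\end{equation}
Put $\zeta=\Lambda^{-1/2}\psi$.

\medskip
\textbf{3.} \emph{The transport equation.}
Let
\[
F=\frac1{2c\,t_-}\Big(G+c_1t_+D_y\zeta+\dot\Omega\cdot\partial_\Omega G+\dot m\,\frac{y_T-c\,t_T}m\Big).
\]
The coefficient of $\dot m$ is $-\frac12+O(\eps)$. So there is a unique $\dot m$ for which $F$ has zero mean on $\TT^\nu\times\TT$. Since $\partial_\Omega G=O(\eps)$, we have $|\dot m|+\|F\|\lessapprox\eps_n$.

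By \eqref{NR1}, the equation $\partial_+\eta^-=\Pi F$ has a unique solution of zero mean with $\eta^-=\Pi\eta^-$. It is real, and $\|\eta^-\|\lessapprox\eps_n$. The function $F$ is even under $(\theta,Y)\mapsto(-\theta,-Y)$, so $\eta^-$ is odd under this map. Put $\eta^+(\theta,Y)=\eta^-(\theta,-Y)$.

\medskip
\textbf{4.} \emph{The new approximate solution.}
Define $\dot\uu$ by \eqref{variation}, and let $\uu_{n+1}=\uu+\dot\uu$.

The reflection $Y\mapsto-Y$ exchanges $\eta^+$ with $\eta^-$, $t_+$ with $t_-$, $y_+$ with $-y_-$, and $\xi_+$ with $-\xi_-$. So $\eta t$ is even in $Y$, and $\eta y$ and $\eta\xi$ are odd in $Y$. All three are odd under $(\theta,Y)\mapsto(-\theta,-Y)$. Hence $\uu_{n+1}$ is symmetric, and it is real. Also $|\dot\uu|_{\sigma_{n+1}}\lessapprox\eps_n$, which gives the first bound in \eqref{H3}.

In Lemma \ref{triangular} we have $\|\mathcal R_1\|+\|\mathcal R_2\|\lessapprox\eps_n^2$, by \eqref{H1} and \eqref{Gsym}. With \eqref{solveE} and Step 3, this gives
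\[
\|E+\dot E\|+\|G+\dot G\|\lessapprox\eps_n^{3/2}.
\]
By Lemma \ref{maps}, the second-order Taylor remainders are at most $C\eps^{-1}|\dot\uu|^2\lessapprox\eps_n^{3/2}$. The new residual is therefore at most $\eps_n^{3/2-1/10}\le\eps_{n+1}$.

\medskip
\textbf{5.} \emph{The new diagonalization.}
Let $[R]$ be the block-diagonal part of the $\theta$-mean of $R$. By Step 1, we can solve
\[
\omega\cdot\partial_\theta X+\cN X-X\cN=[R]-\Pi R
\]
block by block, with $[X]=0$. Within the tangential block the weights in the norm are comparable. Hence $\|X\|\le C\delta^{-1}\eps_n^{1/2}$. We have
\[
(\omega\cdot\partial_\theta+\cN+R)(\mathrm{Id}+X)=(\mathrm{Id}+X)\big(\omega\cdot\partial_\theta+\cN+[R]+R'\big),
\]
where
\[
R'=(\mathrm{Id}+X)^{-1}\big((1-\Pi)R+RX-X[R]\big),\qquad \|R'\|\lessapprox\eps_n .
\]
Put $\Phi_{n+1}=\Phi(\mathrm{Id}+X)$ and $B_{n+1}=B_n+[R]$. The remaining bounds in \eqref{H3} follow, and $\|\Phi_{n+1}-\mathrm{Id}\|\lessapprox\eps$.

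Let $\Delta\omega=\omega_{n+1}-\omega_n$ and $\Delta A=A(\omega_{n+1})-A(\omega_n)$. The matrix $\Delta A$ is supported in the tangential block, and $|\Delta\omega|+\|\Delta A\|\lessapprox\eps_n/\eps$. Identity \eqref{H2} holds at step $n+1$ with
\[
R_{n+1}=R'+\Phi_{n+1}^{-1}\Big((\Delta\omega\cdot\partial_\theta\Phi_{n+1})+[\Delta A,\Phi_{n+1}]
+\big(R(\uu_{n+1})-R(\uu_n)\big)\Phi_{n+1}\Big).
\]
In the first two terms in the parentheses, $\Phi_{n+1}$ may be replaced by $\Phi_{n+1}-\mathrm{Id}$. They are thus $\lessapprox(\eps_n/\eps)\,\eps=\eps_n$. The third term is $\lessapprox\eps_n$ by \eqref{Rbound}. Hence $\|R_{n+1}\|\le\eps_n^{9/10}\le\eps_{n+1}^{1/2}$.

All the operations above are holomorphic in $s$. This completes the induction.
\end{proof}

\subsection{The measure of the excluded profiles}

\begin{lemma}\label{measure}
For every $n\ge0$, $\ \operatorname{meas}(K_n\setminus K_{n+1})\le C\delta_n^{1/(2d)}$.
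\end{lemma}

\begin{proof}
We write $\delta=\delta_n$ and $N=N_n$, and divide the proof into three steps.

\medskip
\textbf{1.} \emph{Extension to $I$.}
For $l<n$, multiply $\omega_{l+1}-\omega_l$ and $B_{l+1}-B_l$ by a smooth real cutoff. We take it equal to $1$ on $K_{l+1}$, supported in the $\delta_l^2/2$-neighborhood of $K_{l+1}$, and with derivatives of order $j$ bounded by $C\delta_l^{-2j}$. Summing over $l$, we obtain extensions of $\omega_n$ and $B_n$ from $K_n$ to $I$, which we denote by the same letters. As in \eqref{incr}, $\omega_n-\lambda_\jj$ and all blocks of $B_n$ are $O(\eps^{1/2})$ in $C^d(I)$. The extension of $\omega_n$ is real.

Put $\lambda_\alpha=\lambda_b$ if $\alpha=\{b\}$ is normal, and $\lambda_\alpha=0$ for the other two blocks. Then
\[
-\ii\,\mathcal H_{\alpha\beta}(k)=\phi\,\mathrm{Id}+M,\qquad
\phi=\omega_n\cdot k+\lambda_\alpha-\lambda_\beta\in\RR,\qquad \|M\|_{C^d(I)}\le C\eps^{1/2}.
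\]
For $k\ne0$, choose $i$ with $|k_i|$ maximal, and let $\partial=\partial_{s_i}$. Condition \ref{trans} gives
\begin{equation}\label{slope}
|\partial\phi|\ge\tfrac12|k_i|\quad\text{on }I .
\end{equation}
The derivatives of $\phi$ of orders $1,\dots,d$ are $O(|k|)$.

\medskip
\textbf{2.} \emph{A single condition.}
Let $\mathcal H_{\alpha\beta}(k)$ act on a space of dimension $d'\le d$. We claim that \eqref{NR2} fails for this triple $(k,\alpha,\beta)$ on a set of measure at most $C\delta^{1/d'}$.

At a point where it fails, $\phi\,\mathrm{Id}+M$ has a singular value less than $\delta$. Hence $|\phi|\le2\delta_0$ there, and $\Gamma:=\operatorname{Re}\det(\phi\,\mathrm{Id}+M)$ satisfies $|\Gamma|\le C\delta$.

Fix a line parallel to the $s_i$-axis. By \eqref{slope}, the set $\{|\phi|\le2\delta_0\}$ on this line is an interval. Apply $\partial^{d'}$ to the determinant on this interval. In each resulting term, either every factor is differentiated exactly once, or some factor is not differentiated and is $O(\delta_0)$. Thus
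\[
\partial^{d'}\Gamma=d'!\,(\partial\phi)^{d'}+O\big(\delta_0|k|^{d'}\big),
\]
and $|\partial^{d'}\Gamma|\ge1/C$ for small $\eps$.

If the set $\{|\Gamma|\le C\delta\}$ in the interval has length $\ell$, it contains $d'+1$ points at mutual distances at least $\ell/(2d')$. The divided difference of $\Gamma$ at these points is $O(\delta\ell^{-d'})$, and it equals a value of $\partial^{d'}\Gamma/d'!$. So $\ell\le C\delta^{1/d'}$. Fubini's theorem proves the claim.

\medskip
\textbf{3.} \emph{Counting.}
Condition \eqref{NR1} can fail only for $|l|\le CN$. By \eqref{slope}, it removes a total measure of at most $CN^{\nu+1}\delta^{1/2}$.

Condition \eqref{NR2} can fail only if $|\lambda_\alpha-\lambda_\beta|\le CN$. There are $O(N^{\nu+1})$ such triples in which $\alpha$ or $\beta$ is not normal. They remove a measure of at most $CN^{\nu+1}\delta^{1/d}$.

For normal blocks $\{b\}$ and $\{b'\}$ and $s\in K_n$, Lemma \ref{spectral}(i) and the bound on $\|B_n\|$ give
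\[
\phi+M=\omega_n\cdot k+b-b'+O\big(1/\min(|b|,|b'|)\big).
\]
So \eqref{NR2} follows from \eqref{NR1} when $\min(|b|,|b'|)\ge C\delta^{-1/2}$. There remain $O(N^{\nu+1}\delta^{-1/2})$ triples, each with $d'=1$. They remove a measure of at most $CN^{\nu+1}\delta^{1/2}$.

Since $N^{\nu+1}=\delta^{-1/(2d)}$ and $d\ge4$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{family}}
Let $K_\infty=\bigcap_nK_n$. By Lemma \ref{measure},
\[
\operatorname{meas}(I\setminus K_\infty)\le C\sum_n\delta_n^{1/(2d)}\le C\eps^{\kappa/d}.
\]
Fix $s\in K_\infty$. By \eqref{H1} and \eqref{H3}, the sequence $\uu_n$ converges in $|\cdot|_\sigma$ to a real symmetric $\uu=(\tau,\chi,\xi,m,\Omega)$ with
\[
E(\uu)=0,\qquad |\uu-\uu_0|_\sigma\le C\eps^{9/5}.
\]
In particular, $|\Omega-\lambda_\jj|\le C\eps^{4/5}$.

We have $|\omega-\omega_n|\le C\eps_n^{2/5}$. So \eqref{NR1} gives $|\omega\cdot k|\ge\frac12\delta_n^{1/2}$ for $0<|k|\le N_n$. Since $\delta_n$ is a fixed negative power of $N_n$ and $N_{n+1}=N_n^{4/3}$, the vector $\Omega=\omega/m$ is Diophantine.

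The map
\[
\Psi(\theta,Y)=\big(\theta+\Omega\,\tau(\theta,Y),\ Y+\chi(\theta,Y)\big)
\]
is $O(\eps)$-close to the identity in $C^3$. Hence it is a real-analytic diffeomorphism of $\TT^\nu\times\TT$. It commutes with $\theta\mapsto-\theta$ and with $Y\mapsto-Y$. By the chain rule, for any function $f(\theta,y)$,
\[
D_t(f\circ\Psi)=(\Omega\cdot\partial_\theta f)\circ\Psi,\qquad D_y(f\circ\Psi)=(\partial_yf)\circ\Psi .
\]
Put $\Xi=\xi\circ\Psi^{-1}$. Then $E(\uu)=0$ becomes
\[
Z\,(\Omega\cdot\partial_\theta)^2\Xi+\partial_yP(Z\Xi_y)=0 ,
\]
so $\Xi(\Omega t,y)$ solves \eqref{wave}. The function $\Xi$ is even in $\theta$ and odd in $y$, and
\[
\|\Xi-\xi_a\|_{C^2}\le\|\Xi-\xi\|_{C^2}+\|\xi-\xi_a\|_{C^2}\le C\eps^2+C\eps^{9/5}.
\]
For small $\eps$, this gives \eqref{close} and $|Z\Xi_y|\le\frac12$. Thus $a\in\cA(w_s,\jj)$, and the theorem holds with $\kappa'=\kappa/d$. \qed

\section{Additional Remarks}

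\subsection{Compression at every time}
The local characters of the forward and backward waves are given by the signs of $u_x\pm p_x/\sqrt{-p_v}$, and a negative sign means compression; see \cite{CY,CCZ}.

\begin{proposition}\label{compression}
Let $a\in\cA(w,\jj)$ be small. Then the corresponding solution contains a compression at every time $t\in\RR$.
\end{proposition}

\begin{proof}
Suppose that both characters are nonnegative everywhere at some time. Their sum $2u_x$ has zero mean, so both vanish. Then $p$ is constant at that time, and $u=0$ because $u$ is odd. By uniqueness of smooth solutions, the flow is stationary. Since $\Omega$ is Diophantine, $\Xi$ is then independent of $\theta$. This contradicts \eqref{close}.
\end{proof}

So the decompression of \cite{CCZ} need not be a transient event. In these solutions it goes on forever, with arbitrarily many interacting frequencies.

\subsection{The exceptional set}
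Some profiles must be excluded from Theorem \ref{main}. For constant entropy, $\lambda_j=j$, and every nonconstant periodic solution breaks down \cite{Lax,CPZ}. The obstruction already appears in \eqref{first}, where the divisor $\lambda_{j_i}-j_i$ vanishes and the distortion of the characteristics grows linearly in time. A varying entropy moves the acoustic frequencies off the integers, and the distortion becomes oscillatory.

Theorem \ref{main} is a small amplitude result, and the meaning of ``small'' depends on the profile and on the modes. It makes no assertion about the excluded amplitudes or about the stability of the solutions. It does not provide a necessary and sufficient condition for breakdown of general nonisentropic data.

\appendix
\section{Estimates for the Acoustic Modes}

We prove Lemma \ref{spectral} near a given $w^*\in\cP$. The map $w\mapsto Q$ is holomorphic from the complexification of $\cP$ to the algebra of width $3\sigma$, and it is bounded near $w^*$.

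\medskip
\textbf{1.} \emph{Eigenvalues.}
At $w^*$ the eigenvalues are simple and positive, and $|\lambda_j^2-j^2|\le\sup|Q|$ by the min-max principle. So there is $\rho>0$ such that the discs of radius $2\rho$ about the $\lambda_j^2(w^*)$ are disjoint and do not contain $0$. On the circles of radius $\rho$, the resolvent has norm at most $1/\rho$.

If $\sup|Q(w)-Q(w^*)|$ is small compared with $\rho$, the Riesz projections $P_j(w)$ for these circles are holomorphic, have rank one, and are uniformly close to $P_j(w^*)$; see \cite{Kato}. We normalize $P_j(w)\varphi_j(w^*)$ by the bilinear condition $\frac2\pi\int_0^\pi\varphi_j^2=1$. This gives holomorphic eigenfunctions that are uniformly bounded in $L^2$. Moreover,
\[
|\lambda_j^2(w)-\lambda_j^2(w^*)|\le C\sup|Q(w)-Q(w^*)| .
\]
The assertions on $\lambda_j$ in (i) follow.

\medskip
\textbf{2.} \emph{Localization of the eigenfunctions.}
In the basis $\sin ly$, multiplication by an even function $W(y)$ has the matrix $\hat W(l-l')-\hat W(l+l')$. Since $|l-l'|\le l+l'$, its column sums with the weight $e^{\sigma'|l-l'|}$ are at most $2\|W\|_{\sigma'}$.

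Write $\varphi_j=\sum_l\varphi_{jl}\sin ly$. The coefficients are summable, and
\[
(l^2-\lambda_j^2)\,\varphi_{jl}=-\sum_{l'}\big(\hat Q(l-l')-\hat Q(l+l')\big)\varphi_{jl'} .
\]
For $|l-j|\ge L$ we have $|l^2-\lambda_j^2|\ge L-C$. For $L'>0$, let
\[
\Sigma=\sum_l|\varphi_{jl}|\,e^{3\sigma\min(|l-j|,L')}<\infty .
\]
The terms with $|l-j|\ge L$ contribute at most $2\|Q\|_{3\sigma}\Sigma/(L-C)$. This is at most $\Sigma/2$ for a large fixed $L$. The other terms are bounded by a constant, by the $L^2$ bound. Letting $L'\to\infty$, we obtain
\begin{equation}\label{local}
|\varphi_{jl}|\le Ce^{-3\sigma|j-l|}.
\end{equation}
In particular, $\sup|\varphi_j|\le C$.

\medskip
\textbf{3.} \emph{Change of basis.}
For real $w$, the matrix $(\varphi_{jl})$ is orthogonal. By \eqref{local} and analytic continuation, its transpose is its inverse for complex $w$ as well. By \eqref{local}, both matrices have bounded column sums with the weight $e^{2\sigma|j-l|}$. This proves (ii). Conjugating the multiplication matrix of Step 2 by these matrices, for each Fourier mode in $\theta$, proves (iii). \qed

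\begin{thebibliography}{99}

\bibitem{BBHM} P. Baldi, M. Berti, E. Haus, and R. Montalto, \emph{Time quasi-periodic gravity water waves in finite depth}, Invent. Math., 214 (2018), pp. 739--911.

\bibitem{BBM} P. Baldi, M. Berti, and R. Montalto, \emph{KAM for quasi-linear and fully nonlinear forced perturbations of Airy equation}, Math. Ann., 359 (2014), pp. 471--536.

\bibitem{BBP} M. Berti, L. Biasco, and M. Procesi, \emph{KAM for reversible derivative wave equations}, Arch. Ration. Mech. Anal., 212 (2014), pp. 905--955.

\bibitem{BFPT} M. Berti, R. Feola, M. Procesi, and S. Terracina, \emph{Reducibility of Klein--Gordon equations with maximal order perturbations}, preprint, 2024.

\bibitem{CCZ} G. Chen, G.-Q. Chen, and S. Zhu, \emph{Formation of singularities and existence of global continuous solutions for the compressible Euler equations}, SIAM J. Math. Anal., 53 (2021); arXiv:1905.07758.

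\bibitem{CPZ} G. Chen, R. Pan, and S. Zhu, \emph{Singularity formation for the compressible Euler equations}, SIAM J. Math. Anal., 49 (2017), pp. 2591--2614.

\bibitem{CY} G. Chen and R. Young, \emph{Shock-free solutions of the compressible Euler equations}, Arch. Ration. Mech. Anal., 217 (2015), pp. 1265--1293.

\bibitem{CF} R. Courant and K. O. Friedrichs, \emph{Supersonic Flow and Shock Waves}, Interscience, New York, 1948.

\bibitem{Kato} T. Kato, \emph{Perturbation Theory for Linear Operators}, 2nd ed., Springer, Berlin, 1976.

\bibitem{KR} D. I. Ketcheson and G. Russo, \emph{Solitary wave formation in the compressible Euler equations}, arXiv:2412.11086.

\bibitem{Kuksin} S. B. Kuksin, \emph{Hamiltonian perturbations of infinite-dimensional linear systems with an imaginary spectrum}, Funct. Anal. Appl., 21 (1987), pp. 192--205.

\bibitem{Lax} P. Lax, \emph{Development of singularities of solutions of nonlinear hyperbolic partial differential equations}, J. Math. Phys., 5 (1964), pp. 611--613.

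\bibitem{MR} A. Majda and R. Rosales, \emph{Resonantly interacting weakly nonlinear hyperbolic waves. I. A single space variable}, Stud. Appl. Math., 71 (1984), pp. 149--179.

\bibitem{MRS} A. Majda, R. Rosales, and M. Schonbek, \emph{A canonical system of integrodifferential equations arising in resonant nonlinear acoustics}, Stud. Appl. Math., 79 (1988), pp. 205--262.

\bibitem{Montalto} R. Montalto, \emph{Quasi-periodic solutions of forced Kirchhoff equation}, NoDEA Nonlinear Differential Equations Appl., 24 (2017), Art. 9.

\bibitem{Moser} J. Moser, \emph{A rapidly convergent iteration method and non-linear differential equations. II}, Ann. Scuola Norm. Sup. Pisa, 20 (1966), pp. 499--535.

\bibitem{Pego} R. L. Pego, \emph{Some explicit resonating waves in weakly nonlinear gas dynamics}, Stud. Appl. Math., 79 (1988), pp. 263--270.

\bibitem{PLV} N. P. Petrov, R. de la Llave, and J. A. Vano, \emph{Torus maps and the problem of a one-dimensional optical resonator with a quasiperiodically moving wall}, Phys. D, 180 (2003), pp. 140--184.

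\bibitem{Poschel} J. P\"oschel, \emph{A KAM-theorem for some nonlinear partial differential equations}, Ann. Scuola Norm. Sup. Pisa Cl. Sci., 23 (1996), pp. 119--148.

\bibitem{PT} J. P\"oschel and E. Trubowitz, \emph{Inverse Spectral Theory}, Academic Press, Boston, 1987.

\bibitem{SR} M. Shefter and R. Rosales, \emph{Quasiperiodic solutions in weakly nonlinear gas dynamics. I. Numerical results in the inviscid case}, Stud. Appl. Math., 103 (1999), pp. 279--337.

\bibitem{TY09} B. Temple and R. Young, \emph{A paradigm for time-periodic sound wave propagation in the compressible Euler equations}, Methods Appl. Anal., 16 (2009), pp. 341--364.

\bibitem{TY} B. Temple and R. Young, \emph{The nonlinear theory of sound}, arXiv:2305.15623.

\bibitem{Wayne} C. E. Wayne, \emph{Periodic and quasi-periodic solutions of nonlinear wave equations via KAM theory}, Comm. Math. Phys., 127 (1990), pp. 479--528.

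\bibitem{Zehnder} E. Zehnder, \emph{Generalized implicit function theorems with applications to some small divisor problems. I}, Comm. Pure Appl. Math., 28 (1975), pp. 91--140.

\end{thebibliography}

\end{document}
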